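# Homological mirror symmetry for Newton nondegenerate polynomials and the Berglund–Hübsch conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Fukaya–Seidel category of every polynomial on $\mathbb C^n$ that is nondegenerate for its Newton polytope, and of every convenient Newton nondegenerate hypersurface singularity. It is the category of graded matrix factorizations of an explicit function on a toric stack. The critical locus of the polynomial need not be isolated. In particular, we prove homological Berglund–Hübsch mirror symmetry for all invertible polynomials in any number of variables. We also obtain mirrors for the Landau–Ginzburg models that Jeffs attaches to singular hypersurfaces and complete intersections.

## 1. Introduction

Jeffs [J] identifies the Fukaya category of a singular hypersurface $\{f=0\}\subset\mathbb C^n$ with the Fukaya–Seidel category of the polynomial $x_0f$ on $\mathbb C^{n+1}$. He conjectures the analogue for complete intersections. Mirror symmetry for these varieties thus becomes the problem of computing Fukaya–Seidel categories of polynomials on affine space.

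### Previous results

For nondegenerate Laurent polynomials on $(\mathbb C^*)^n$, the problem is solved by combining the coherent–constructible correspondence [Bo, FLTZ, Ku], computations of skeleta [GS, Z], and [GPS2]. On $\mathbb C^n$, mirrors are predicted by [BH, HV, Cl], but to my knowledge the equivalence was known only for special families.

Nadler [N] treated $x_1\cdots x_n$; see also [AA]. The most studied case is the homological Berglund–Hübsch conjecture for invertible polynomials ([Tak]; [G, Conjecture 1.3]).

- Futaki and Ueda proved it for Brieskorn–Pham polynomials and for sums of polynomials of types A and D [FU1, FU2].
- Habermann and Smith proved it in two variables [HS].
- For chain polynomials, Polishchuk and Varolgunes gave a recursion that is proved on the B-side and sketched on the A-side [PV].
- Gammage [G] outlines a deformation strategy for the general case, from unpublished work with J. Smith. He proves a $\mathbb Z/2$-graded statement for Milnor fibres, conditional in general on a further conjecture.

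### Statement of results

Fix a field $k$. All categories are $k$-linear and $\mathbb Z$-graded. We write $\mathcal W(X,\mathfrak f)$ for the idempotent-complete pretriangulated envelope of the partially wrapped Fukaya category with stop $\mathfrak f$ [GPS1].

**The A-side.** Let $f\neq0$ be a polynomial on $\mathbb C^n$ with $f(0)=0$. We treat two cases.

- *Global.* Let $\Gamma$ be the union of the faces of $\operatorname{conv}(\{0\}\cup\operatorname{supp}f)$ that do not contain $0$.
- *Local.* Assume $f$ is convenient, meaning that it contains a pure power of each variable. Let $\Gamma$ be the union of the compact faces of $\operatorname{conv}(\operatorname{supp}f)+\mathbb R^n_{\ge0}$.

We call $f$ *nondegenerate* if, for each face of $\Gamma$, the sum of the terms of $f$ on that face has no critical point in $(\mathbb C^*)^n$. This holds for generic coefficients [Ko].

The Fukaya–Seidel category is the category of a ball $\Omega$ stopped at a page of the Milnor fibration:
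$$\mathcal W(f)=\mathcal W(\Omega,F),\qquad F=\partial\Omega\cap f^{-1}[r,\infty).$$
In the global case, $r$ is large and then $\Omega$ is large. In the local case, $\Omega$ is small and then $r>0$ is small. Section 2 checks that this is well defined.

**The B-side.** Let $\Sigma$ be a simplicial fan in $\mathbb R^n_{\ge0}$ with a chosen nonzero lattice vector on each ray, not necessarily primitive. Let $A$ be the set of these vectors. We identify a cone with its set of generators when writing $v\in\sigma$. Put
$$U_\Sigma=\{z\in\mathbb A^A:\{v:z_v=0\}\in\Sigma\},\qquad y_j=u_j\prod_{v\in A}z_v^{v_j},\qquad w=y_1+\dots+y_n.$$
So $w$ is a function of $(z,u)\in U_\Sigma\times\mathbb G_m^n$. Grade by the free abelian group with basis $\deg z_v$ and $\vec c$, choosing $\deg u_j$ so that $\deg y_j=\vec c$.

Let $\mathrm{MF}(\Sigma)$ be the idempotent-complete derived category of graded coherent factorizations of $w$, with $[2]=(\vec c\,)$. Geometrically, $w$ is the sum of the $n$ coordinate characters on the toric stack of $\Sigma$.

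**Theorem 1.** *Let $f$ be nondegenerate, in the global or the local sense. Let $\Sigma$ be the fan over a regular lattice triangulation of $\Gamma$, with vertex set $A$. Then*
$$\mathcal W(f)\simeq\mathrm{MF}(\Sigma).$$

Regular means that $\Sigma$ carries a strictly convex piecewise linear function. Such triangulations always exist.

**Corollary 2 (Berglund–Hübsch).** *Let $(a_{ij})$ be any $n\times n$ matrix of nonnegative integers with nonzero determinant. Put $f=\sum_i\prod_jx_j^{a_{ij}}$ and $f^T=\sum_j\prod_iz_i^{a_{ij}}$. Then $\mathcal W(f)$ is equivalent to the category of maximally graded matrix factorizations of $f^T$.*

This includes all chain and loop polynomials.

**Corollary 3 (singular varieties).** *Let $f_1,\dots,f_l$ be generic polynomials with prescribed supports; their zero locus may be singular. Then $\mathcal W(\zeta_1f_1+\dots+\zeta_lf_l)\simeq\mathrm{MF}(\Sigma)$, where $\Sigma$ is the fan over a regular triangulation of their Cayley polytope. For $f$ as in Corollary 2, with maximal gradings,*
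$$\mathcal W(x_0(f-1))\simeq\mathrm{MF}(\mathbb A^{n+1},\,f^T+z_0z_1\cdots z_n),$$
$$\mathcal W(x_0f)\simeq\mathrm{MF}(\{z_0\ne0\},\,f^T+z_0z_1\cdots z_n).$$

Under Jeffs's Knörrer equivalences, the last two left-hand sides are the categories of the smooth fibre $f^{-1}(1)$ and the singular fibre $f^{-1}(0)$. The first formula then becomes the $\mathbb Z$-graded Lekili–Ueda conjecture [LU]. The second says that the degeneration is mirror to removing a divisor. Jeffs presents a Landau–Ginzburg sector by a Milnor tube rather than a ball. I do not prove the customary identification of these presentations, and no numbered result here uses it.

The main step is a coherent–constructible correspondence for $\mathbb C^n$. Put
$$\Pi_\sigma=\{\theta\in\mathbb R^n:\langle v,\theta\rangle\in\mathbb Z\text{ for all }v\in\sigma\},\qquad \widetilde\Lambda=\bigcup_{\sigma\in\Sigma}\Pi_\sigma\times\sigma .$$
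Let $\Lambda\subset\mathbb C^n$ be the image of $\widetilde\Lambda$ under
$$(\theta,\xi)\longmapsto\big(\sqrt{\xi_j}\,e^{2\pi i\theta_j}\big)_j.\tag{1.1}$$
It is a closed semialgebraic isotropic cone, the symplectic cut of the skeleton of [FLTZ].

**Theorem 4.** *For every simplicial fan $\Sigma$ in $\mathbb R^n_{\ge0}$ with chosen ray generators, $\mathcal W(\mathbb C^n,\partial_\infty\Lambda)\simeq\mathrm{MF}(\Sigma)$.*

Section 2 reduces Theorem 1 to Theorem 4 by a contact flow. Sections 3–6 prove Theorem 4 by realizing both sides as the same subquotient of a category of factorizations with rational exponents. The use of all roots of the coordinates is inspired by Vaintrob's treatment of the torus [V], and the floor maps of Section 4 go back to Bondal [Bo].

Sheaves are unbounded complexes, and $SS$ denotes microsupport. We use the results of [KS] in this setting, as in [Tam, §2.1].

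## 2. From the polynomial to the skeleton

We use two facts from [GPS1, §1.1]. The category $\mathcal W(X,F)$ is invariant under deformations of Liouville pairs, and replacing a Liouville hypersurface $F$ by its core does not change it.

**Lemma 2.1.** *Let $\varphi_t$ be a contact flow on $\partial_\infty X$. Let $\mathfrak f$ be closed, with $\varphi_t\mathfrak f\subset\mathfrak f$ for $t\ge0$, and let $\mathfrak a=\bigcap_t\varphi_t\mathfrak f$ be its attractor. Then $\mathcal W(X,\mathfrak f)\to\mathcal W(X,\mathfrak a)$ is an equivalence.*

*Proof.* By compactness, a Lagrangian or a wrapping that avoids $\mathfrak a$ avoids some $\varphi_t\mathfrak f$. So it suffices to treat the inclusion $\varphi_t\mathfrak f\subset\mathfrak f$. Extend the flow to a Hamiltonian flow on $X$.

If $L$ avoids $\varphi_t\mathfrak f$, so does $\varphi_{-s}L$ for $0\le s\le t$, and $\varphi_{-t}L$ avoids $\mathfrak f$. This gives essential surjectivity.

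Given $L,K$ avoiding $\mathfrak f$, cut off the Hamiltonian so that it vanishes near $L\cup K$ and is unchanged near $\mathfrak f$. Its time-$t$ map induces an isomorphism $HW_{\mathfrak f}(L,K)\to HW_{\varphi_t\mathfrak f}(L,K)$. The cutoffs form a convex set, so this isomorphism does not depend on the cutoff. A cutoff vanishing near a given wrapping of $L$ acts as the natural map on the classes represented by that wrapping. Hence the natural map is this isomorphism. ∎

### 2.1. Milnor pages

A *ball* will mean a domain $\Omega=\{\phi\le1\}$, where $\phi=\sum_{v\ne0}b_v|x^v|^2$ is a finite sum with all $b_v\ge0$ and all $b_{e_j}>0$. Its Liouville form is
$$\alpha=\operatorname{Im}\partial\phi=\sum_j\xi_j\,d\arg x_j,\qquad\xi=\sum_vb_v|x^v|^2v.$$
The map $x_j\mapsto x_j\sqrt{\xi_j/|x_j|^2}$ is smooth and proper, and pulls back $\sum|x_j|^2d\arg x_j$ to $\alpha$. It therefore identifies the completion of $\Omega$ with standard $\mathbb C^n$. After radial projection, it identifies $\partial\Omega$ with $S^{2n-1}$.

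A *tangency* is a point of $\partial\Omega$ where $df=\lambda\,\partial\phi$ for some $\lambda\in\mathbb C$. There
$$Df:=(x_j\partial_jf)_j=\lambda\xi.$$
Call $(\Omega,f,r)$ *admissible* if every tangency with $|f|\ge r$ satisfies
$$|f|>\sqrt2\,r,\qquad\lambda\ne0,\qquad|\arg(\lambda/f)|<\pi/4.$$

**Lemma 2.2.** *For an admissible triple, the page $F$ is a Liouville hypersurface, and $\mathcal W(\Omega,F)\simeq\mathcal W(\Omega,\partial\Omega\cap\{\operatorname{Re}f\ge r\})$. This category is constant along paths of admissible triples.*

*Proof.* We use the contact form $\alpha'=e^{-C|f|^2}\alpha$ with $C\gg0$, as in [CNP]. Let $a$ be the derivative of $f$ along the Reeb field of $\alpha$. Let $b\ge0$ be the squared norm of $df$ on the contact distribution. The zeros of $b$ are the tangencies, and there $a=i\lambda$.

For a real function $h$ on $\mathbb C$, the contact field with $\alpha$-Hamiltonian $h(f)$ satisfies $\dot f=ha+ib\nabla h$. In particular, the Reeb field $R'$ of $\alpha'$ satisfies
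$$R'(\arg f)=e^{C|f|^2}\big(\operatorname{Im}(a/f)+2Cb\big).$$
For large $C$ this is positive on $\{|f|\ge r\}$, so $d\alpha'$ is symplectic on $F$.

Put $I=\operatorname{Im}f$, and let $V$ be the contact field with $\alpha'(V)=-I$. Then
$$e^{-C|f|^2}V(\operatorname{Re}f)=-I\operatorname{Re}a+b+2CbI^2,$$
$$e^{-C|f|^2}V(\arg f)=-I\big(\operatorname{Im}(a/f)+b/|f|^2+2Cb\big).$$
Consider the first expression on $\{\operatorname{Re}f=r\}$. Where $I=0$, admissibility gives $b>0$. Where $b=0$, it gives $\pi/4<|\arg f|<\pi/2$, hence $-I\operatorname{Re}a=I\operatorname{Im}\lambda>0$. So the expression is positive for large $C$, and $\{\operatorname{Re}f\ge r\}$ is forward invariant.

The second expression shows that the attractor lies in $F$ and that $V$ is tangent to $F$. On $F$ we have $d\alpha'(V,\cdot)=-R'(I)\alpha'$, so $V$ is a negative multiple of the Liouville field. Thus $F$ is a Liouville domain and the attractor is its core. Apply Lemma 2.1. Finally, $C$ can be chosen uniformly along a path. ∎

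**Lemma 2.3.** *For nondegenerate $f$, the triples used to define $\mathcal W(f)$ are admissible, for balls of any shape. The category $\mathcal W(f)$ depends only on $\Gamma$.*

*Proof.* Put $N=\max_{v\in A}|x^v|$. Nondegeneracy is equivalent to an estimate
$$|Df|\ge cN,\qquad c>0,\tag{2.1}$$
for large $N$ in the global case, and for small $x$ in the local case. Indeed, in these regimes the limit points of the normalized monomials $(x^v/N)_v$ are the points of the torus orbits attached to faces of $\Gamma$. At such a point, $Df/N$ tends to the corresponding expression for the face polynomial. The estimate is locally uniform in the coefficients.

Write $f=\sum c_vx^v$. At a tangency in this range, put $h=\sum\xi_j\log|x_j|/\sum\xi_j$, with $0\log0=0$. All monomials of $f$ satisfy $|x^v|\le N$, and $t\log t$ is bounded on $[0,1]$. Therefore
$$\lambda h\sum_j\xi_j=\sum_vc_vx^v\log|x^v|=f\log N+O(N).\tag{2.2}$$

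If $\Omega$ contains the polydisc of radius $R$, then $h\ge\log R$, because $\phi$ is convex in $\log|x|$ with gradient $2\xi$. If $\Omega$ lies in the polydisc of radius $1/R$, then $h\le-\log R$. In either case $h$ has the sign of $\log N$, and the left side of (2.2) has modulus at least $cN\log R$. As $R\to\infty$, we get
$$\arg(\lambda/f)\to0,\qquad|f|\ge\frac{cN\log R}{2|\log N|}.$$
In the global case, take $r$ so large that $|f|\ge r$ forces $N>1$ and (2.1); then take $R$ large. In the local case, $f$ is nonzero on the compact set of tangencies, so any small $r$ works.

Both conditions on $\Omega$ are convex conditions on $\phi$. Nondegenerate polynomials of bounded degree with given $\Gamma$ form a Zariski open, hence connected, set. Lemma 2.2 gives the independence. ∎

### 2.2. Degeneration to coordinate subspaces

Let $\widehat A=A\sqcup\{e_1,\dots,e_n\}$. Let $\widehat\Sigma$ be a simplicial fan with support $\mathbb R^n_{\ge0}$ and generators in $\widehat A$, whose cones with all generators in $A$ are exactly those of $\Sigma$. Let $\mathbb S\subset\mathbb C^{\widehat A}$ be the unit sphere. Let $Z\subset\mathbb S$ consist of the vectors whose support is a cone of $\widehat\Sigma$.

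For $c\in\mathbb R_{>0}^{\widehat A}$, embed $\mathbb C^n$ in $\mathbb C^{\widehat A}$ by $m_v=c_vx^v$. Then $\Omega_c=\{\|m\|\le1\}$ is a ball, and its boundary $Y_c$ is a contact submanifold of $\mathbb S$. Put $f_c=\sum_{v\in A}m_v$.

**Proposition 2.4.** *If $Y_c$ lies in a sufficiently small neighbourhood of $Z$, then*
$$\mathcal W(\Omega_c,Y_c\cap\{\operatorname{Re}f_c\ge\tfrac12\})\simeq\mathcal W(\mathbb C^n,\partial_\infty\Lambda).$$

*Proof. Step 1: a vector field on $\mathbb S$.* Write $m_v=\sqrt{\rho_v}e^{i\vartheta_v}$. Define the $C^1$ functions
$$G=\sum_{A}\operatorname{Re}m_v,\qquad H=\sum_A\rho_v\cos\vartheta_v,\qquad K=-\sum_A\rho_v\sin\vartheta_v.$$
The continuous contact field $V$ with Hamiltonian $K$ is
$$\dot m_v=m_v\big(\tfrac12(\cos\vartheta_v-H)-i\sin\vartheta_v\big)\quad(v\in A),\qquad\dot m_v=-\tfrac12Hm_v\quad(v\notin A).$$
It is tangent to every coordinate subspace, and
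$$VH=\sum_A\rho_v-H^2,\qquad VG\ge\tfrac12\Big(\sum_A|m_v|-HG\Big).$$
Since $|H|\le\sum_A\rho_v\le\min(1,\sum_A|m_v|)$, we get, for every $\delta>0$,
$$VG>0\text{ on }\{G=\tfrac12\},\qquad VH>0\text{ on }\{G\ge\tfrac12,\ H\le1-\delta\}.\tag{2.3}$$
Moreover $H=1$ exactly on $\mathbb S\cap(\mathbb R^A_{\ge0}\times0)$, where $G\ge1$. Fix $\delta_0>0$ such that $H\ge1-\delta_0$ implies $G>\frac12$.

*Step 2: restriction to $Y_c$.* Let $V_c$ be the contact field on $Y_c$ with Hamiltonian $K|_{Y_c}$. We claim that $V_c-V\to0$ uniformly as $Y_c$ approaches $Z$.

Write $V=K\,im+U$, with $U$ in the contact distribution of $\mathbb S$. Let $P$ be the orthogonal projection to the tangent space of the embedded $\mathbb C^n$. Then $V_c$ is $K\,iPm/\|Pm\|^2$ plus the orthogonal projection of $U$ to the contact distribution of $Y_c$.

Suppose points of the $Y_c$ converge to $m\in Z$ with support $\sigma$, and their tangent spaces converge. These spaces contain $(\langle v,\zeta\rangle m_v)_v$ for all $\zeta\in\mathbb C^n$. The generators of $\sigma$ are independent, so the limit space contains $\mathbb C^\sigma$. It therefore contains $m$ and $U$, which proves the claim.

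Thus, given $\delta$, the inequalities (2.3) hold for $V_c$ once $Y_c$ is close to $Z$. They survive a $C^1$-small smoothing of $K$. The stop $\{G\ge\frac12\}$ and the stops
$$\mathfrak n(c,\delta')=Y_c\cap\{H\ge1-\delta'\},\qquad\delta\le\delta'\le\delta_0,$$
are then forward invariant with a common attractor. By Lemma 2.1, the inclusions among them induce equivalences.

*Step 3: the limit.* Identify $Y_c$ with $S^{2n-1}$ as in §2.1. This preserves the arguments of the coordinates and makes $\sum|m_v|^2v$ proportional to $(|x_j|^2)_j$.

Write $(|x_j|^2)_j=\sum r_vv$ in the unique way with $r_v\ge0$ supported on a cone of $\widehat\Sigma$. By compactness and this uniqueness, as $Y_c$ approaches $Z$ we have uniformly
$$m_v\longrightarrow\sqrt{r_v/\textstyle\sum_wr_w}\;e^{i\arg x^v}.$$
So $H|_{Y_c}$ converges uniformly to a function $H_\infty\le1$ with $\{H_\infty=1\}=\partial_\infty\Lambda$.

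Put $\delta_i=2^{-i}\delta_0$. Choose $c_i$ so that $|H-H_\infty|<\delta_i/100$ on $Y_{c_i}$ and Step 2 applies with $\delta=\delta_i/8$. (Such $c_i$ exist for the fan used below, by (2.4); we use the proposition only for that fan.) Then
$$\mathfrak n(c_i,\delta_i)\supset\mathfrak n(c_{i+1},\delta_i/2)\supset\mathfrak n(c_i,\delta_i/4)\supset\mathfrak n(c_{i+1},\delta_i/8).$$
Both composites of two consecutive functors are equivalences, so all three functors are. The stops $\mathfrak n(c_i,\delta_i)$ decrease to $\partial_\infty\Lambda$, and we pass to the limit as in Lemma 2.1. Any $c$ with $Y_c$ close enough to $Z$ can serve as $c_0$. ∎

**Proposition 2.5.** *In the situation of Theorem 1, $\mathcal W(f)\simeq\mathcal W(\mathbb C^n,\partial_\infty\Lambda)$.*

*Proof.* Let $(\nu_v)_{v\in A}$ be the values of a strictly convex piecewise linear function on $\Sigma$. Give the added vectors the heights $\nu_{e_j}=T^j$. Let $\widehat\Sigma$ be the normal fan of the polyhedron $\{\langle v,\cdot\rangle\le\nu_v,\ v\in\widehat A\}$.

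A linear relation among simultaneously tight vectors $v$ also holds among their heights. For large $T$ it cannot involve the added vectors, so it is trivial. Hence for large $T$ the fan $\widehat\Sigma$ is simplicial, independent of $T$, and of the kind required above.

Put $c_v=e^{-s\nu_v}$. If $S\subset\widehat A$ is not a cone, write $\sum_{v\in S}v=\sum_{w\in\sigma}b_ww$ with $\sigma\in\widehat\Sigma$ and $b_w\ge0$. Then
$$\prod_{v\in S}|m_v|=e^{-sg_S}\prod_{w\in\sigma}|m_w|^{b_w},\qquad g_S=\sum_S\nu_v-\sum_\sigma b_w\nu_w>0.\tag{2.4}$$
Each $g_S$ is a polynomial in $T$, so it is bounded away from $0$ for large $T$. Therefore $Y_c$ approaches $Z$ as $s\to\infty$, uniformly in large $T$, and Proposition 2.4 applies.

For $S\subset A$, convexity of the Newton polyhedron gives $\sum b_w\le|S|$ in the global case and $\sum b_w\ge|S|$ in the local case. Put $m_A=(m_v)_{v\in A}$. By (2.4), as $s\to\infty$ the vector $m_A/\|m_A\|$ approaches the set of unit vectors supported on cones of $\Sigma$. This is uniform on $\{\|m_A\|\ge1/(2|A|)\}$ in the global case, and on $\{0<\|m_A\|\le1\}$ in the local case.

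Since $Df_c=\sum_Am_vv$, for large $s$ we get
$$|Df_c|\ge\text{const}\cdot\|m_A\|\tag{2.5}$$
on these sets. So $f_c$ is nondegenerate, and $\mathcal W(f)\simeq\mathcal W(f_c)$ by Lemma 2.3.

It remains to join $(\Omega_c,f_c,\frac12)$ to the triples defining $\mathcal W(f_c)$. Use the balls $\Omega_M$ given by
$$\phi=M^{-2}\|m_A\|^2+\sum_j\eta_j|x_j|^2,\qquad\eta_j=e^{-2sT^j}.$$
Let $M$ range over a compact interval in $[1,\infty)$ in the global case, or in $(0,1]$ in the local case. Consider tangencies as $T\to\infty$ with $s$ fixed. In the global case consider only those with $|f_c|\ge\frac12$.

We claim that $\eta_j|x_j|^2\to0$ at these tangencies. In the local case this holds because the balls stay bounded. In the global case, (2.5) bounds $|\lambda|$ below, so the first equality in (2.2) bounds
$$\sum_j\xi_j\log|x_j|=M^{-2}\sum_A|m_v|^2\log|x^v|+\sum_j\eta_j|x_j|^2\log|x_j|.$$
The first sum on the right is bounded. Each term of the second is at least $-\eta_j$, so each is bounded, and the claim follows.

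In the limit, $m'=m_A/M$ is therefore a unit vector with
$$\sum m'_vv=\lambda'\sum|m'_v|^2v,\qquad\lambda'=\lambda/M.$$
If $m'$ is supported on a cone, this forces $m'_v=\lambda'|m'_v|^2$, hence $\sum m'_v=\lambda'$ and $|\lambda'|\ge1$. By compactness we can fix $s$, independently of $M$, so that every limit satisfies $|f_c|>0.9M$ and $|\arg(\lambda/f_c)|<\pi/8$.

For large $T$, the triple $(\Omega_M,f_c,r)$ is thus admissible for $\frac12\le r\le M/2$ in the global case, and for $0<r\le M/2$ in the local case. Start at $(M,r)=(1,\frac12)$. In the global case, increase $M=2r$ until $r$ is large, then increase $M$. In the local case, decrease $M=2r$, then decrease $r$. Lemma 2.2 finishes the proof. ∎

## 3. Conic sheaves

From now on $\Sigma$ is any fan as in Theorem 4. Fix $\theta^0\in\mathbb R^n$ with $1,\theta^0_1,\dots,\theta^0_n$ independent over $\mathbb Q$. Use the real coordinates
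$$q_j+ip_j=-ie^{-2\pi i\theta^0_j}x_j.$$
At a nonzero point of $\Lambda$, some monomial $x^v$ with $v\in A$ is positive. Hence $\Lambda\cap\{q=0\}=\{0\}$.

Call a sheaf on $\mathbb R^n_q\times\mathbb R_t$ *conic* if it is locally constant along the orbits of $(q,t)\mapsto(rq,r^2t)$, $r>0$. If $p\,dq+dt$ lies in its microsupport, then $t=-\frac12q\cdot p$. So we may record these covectors as a closed cone
$$ss(F)=\{(q,p):(q,-\tfrac12q\cdot p;\ p\,dq+dt)\in SS(F)\}\subset\mathbb C^n.$$

Let $\mathcal C$ be the category of conic sheaves modulo those with $ss=\emptyset$. It is a full subcategory of Tamarkin's category, since his projector preserves conicity [Tam, §2.2]. Let $\mathcal C_\Lambda$ consist of the objects with $ss\subset\Lambda$. It is closed under colimits. Write $F_1\star\dots\star F_n$ for the external product of one-variable objects, convolved in $t$.

**Lemma 3.1.** *$\mathcal W(\mathbb C^n,\partial_\infty\Lambda)$ is the category of compact objects of $\mathcal C_\Lambda$.*

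*Proof.* By [GPS2, Theorem 1.4], for a stably polarized analytic Weinstein manifold whose relative core is subanalytic and isotropic, $\mathcal W^{op}$ is the category of compact microsheaves on the relative core. Complex conjugation preserves $\Lambda$, so neither "op" nor the sign of the Liouville form matters.

Here microsheaves are computed on the Legendrian lift $\widehat\Lambda\subset S^*\mathbb R^{n+1}$ given by $t=-\frac12q\cdot p$. They form a sheaf of categories that is constant along the dilation orbits [NS]. Its global sections are therefore its stalk at the vertex $o=(0;dt)$.

Let $\mathcal S$ be the category of sheaves whose microsupport at infinity lies in $\widehat\Lambda$. Such sheaves are conic, so $\mathcal S$ is also the category of germs of such sheaves at $0$.

Suppose $SS(F)\subset\widehat\Lambda$ near $o$. Since $o$ is the only point of $\widehat\Lambda$ over $0$, the refined cutoff lemma [KS, Proposition 5.2.3] applies. It gives a morphism of germs $F'\to F$ that is an isomorphism on a neighbourhood of $o$, with $SS(F')$ over $0$ contained in a smaller neighbourhood. Thus $F'\in\mathcal S$.

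Every object therefore has a replacement in $\mathcal S$. By the calculus of fractions, the stalk at $o$ is $\mathcal S$ modulo the objects with $o\notin SS$. The same argument identifies this quotient with $\mathcal C_\Lambda$. Indeed, morphisms of germs of conic sheaves extend globally, and a conic sheaf has $ss=\emptyset$ exactly when $o\notin SS$. ∎

**Lemma 3.2.**

1. *There is an equivalence $\Phi:\mathcal C\to Sh(\mathbb R^n)$ taking $\star$ to $\boxtimes$. When all $q_j\ne0$,*
$$(q,p)\in ss(F)\iff\big(p_j/(2|q_j|)\,;\,-q_j|q_j|\big)_j\in SS(\Phi F).$$
2. *Given a closed sector of angle less than $\pi$ in each factor $\mathbb C$, there are $g_j\in SL_2(\mathbb R)$ carrying their nonzero points into $\{q_j>0\}$. There is an autoequivalence $g$ of $\mathcal C$ that acts on $ss$ by $(g_j)_j$ and acts factorwise on $\star$-products.*
3. *$ss(F)$ is the closure of $ss(F)\cap(\mathbb C^*)^n$.*

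*Proof.* (1) The homeomorphism $\tilde q_j=q_j|q_j|$ turns conic sheaves into sheaves conic for the usual dilation. It preserves the condition $ss=\emptyset$, which says that convolution with $k_{[0,\infty)}$ in $t$ vanishes.

Apply the Fourier–Sato transform. It is an equivalence, compatible with products [KS, §3.7], and acts on microsupports by $(z;\zeta)\mapsto(\zeta;-z)$ [KS, Theorem 5.5.5]. The sheaves with $ss=\emptyset$ become those supported where the coordinate dual to $t$ is nonpositive. Restricting to the hyperplane where this coordinate is $1$ gives $\Phi$. The formula follows from $d\tilde q_j=2|q_j|dq_j$.

(2) Apply a shear $t\mapsto t+\sum c_jq_j^2$, then Tamarkin's Fourier transform, then reflections $q_j\mapsto\pm q_j$. That transform has kernel $k_{\{t+q\cdot q'\ge0\}}$. It is an equivalence acting on $ss$ by $(q,p)\mapsto(-p,q)$ [Tam, Theorems 3.5 and 3.6]. Its kernel is conic and is a $\star$-product.

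(3) Otherwise, near some point of $ss(F)$, this set would lie in $\{x_1\cdots x_n=0\}$. Near a point of that part with the fewest vanishing coordinates, it would lie in a single $\{q_j=p_j=0\}$. This contradicts involutivity [KS, Theorem 6.5.4]. ∎

By (1) and (2), $ss(F_1\star\dots\star F_n)\cap(\mathbb C^*)^n\subset\prod_jss(F_j)$.

## 4. Factorizations with rational exponents

Let $P$ be a poset with an action of $\mathbb Z^n$ such that $a\le a+e_j$ for all $a$ and $j$. A *factorization on $P$* consists of:

- a functor $E$ from $P$ to graded vector spaces;
- commuting natural isomorphisms $u_j:E(a+e_j)\to E(a)$ of degree $2$;
- a natural endomorphism $d$ of degree $1$, commuting with the $u_j$, such that $d^2=\sum_jy_j$.

Here $y_j$ is the composite $E(a)\to E(a+e_j)\xrightarrow{u_j}E(a)$. Let $\mathcal B(P)$ be the coderived category of factorizations.

We use two examples, both ordered coordinatewise.

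- $P=\mathbb Z^\sigma$, with $e_j$ acting by $(v_j)_{v\in\sigma}$. These are the graded factorizations of $w$ on the chart $\{z_v\ne0\text{ for }v\notin\sigma\}$.
- $P=J:=\theta^0+\mathbb Q^n$. We write $\mathcal B=\mathcal B(J)$.

In both cases the underlying graded modules have finite global dimension. For $J$ this is because the ring is a countable increasing union of regular rings of fixed dimension [Be]. Hence $\mathcal B(P)$ is the homotopy category of factorizations with projective, or equivalently free, underlying module [P, §3.6].

Call $C\subset J$ *thin* if it is order-convex and $C\cap(C+e_j)=\emptyset$ for all $j$. We apply such terms to subsets of $\mathbb R^n$ by intersecting with $J$. A thin set gives two constructions.

First, let $M$ be a complex of functors on $C$. Extend it by zero and take the direct sum of its $\mathbb Z^n$-translates, shifted so that the $u_j$ have degree $2$. The $y_j$ act by zero, so this is a factorization $\iota M$.

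Second, regard the indicator $k_C$ as a contravariant functor on $J$. For projective $E$, put
$$\langle E,C\rangle=E\otimes_Jk_C.$$
The $y_j$ again act by zero, so this is a complex. For free $E$, it is spanned by the generators located in $C$. It is exact in $k_C$ and commutes with filtered colimits in $k_C$.

### The functor to the toric mirror

Let $\mathcal M$ be the coderived category of graded quasi-coherent factorizations of $w$. Its compact objects form $\mathrm{MF}(\Sigma)$ [BFK, §3]. Write $j_\sigma$ for the inclusion of the chart of $\sigma$. By the Čech resolution, every object is a finite iterated extension of objects $j_{\sigma*}E$.

The floor maps
$$\rho_\sigma:J\to\mathbb Z^\sigma,\qquad\theta\mapsto(\lfloor\langle v,\theta\rangle\rfloor)_{v\in\sigma}$$
are compatible with passing to faces. Derived left Kan extension along them defines $\Theta:\mathcal B\to\mathcal M$, with $j_\sigma^*\Theta=\rho_{\sigma!}$. Its right adjoint $\Psi$ satisfies $\Psi j_{\sigma*}=\rho_\sigma^*$.

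Call $\sigma$ *interior* if it meets $\mathbb R^n_{>0}$. For interior $\sigma$ and $a\in\mathbb Z^\sigma$, the slab
$$C_{\sigma,a}=\{\theta:a_v\le\langle v,\theta\rangle<a_v+1\text{ for all }v\in\sigma\}$$
is thin, because for each $j$ some $v\in\sigma$ has $v_j\ge1$.

**Lemma 4.1.** *The image of $\Psi$ lies in the subcategory generated under shifts and colimits by the objects $\iota k_{C_{\sigma,a}}$ with $\sigma$ interior. Moreover, $\Theta E=0$ if and only if $\langle E,C_{\sigma,a}\rangle=0$ for all interior $\sigma$ and all $a$.*

*Proof.* If $\sigma$ is not interior, some $y_j$ is invertible on its chart. Applying $u_j\partial/\partial u_j$ to $d^2=w$ shows that $y_j$ is null-homotopic on every free factorization. So $\mathcal B(\mathbb Z^\sigma)=0$.

For $\sigma\subset\sigma'$, let $\mathcal O_\sigma$ be the ring of the chart of $\sigma'$ with $z_v$ killed for $v\in\sigma$ and inverted otherwise. Tensor a free factorization $E'$ on that chart with the sequences
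$$0\to k[z_v]\to k[z_v^{\pm1}]\to k[z_v^{\pm1}]/k[z_v]\to0,$$
and filter the last terms by pole order. This builds $E'$, by extensions and colimits, from twists of the objects $E'\otimes\mathcal O_\sigma$.

For non-interior $\sigma$ these objects vanish. For interior $\sigma$ they are ordinary complexes over the regular ring $\mathcal O_\sigma$. So they are generated by twists of $\mathcal O_\sigma$, and they vanish when acyclic.

Finally, $\rho_{\sigma'}^*$ takes the twists of $\mathcal O_\sigma$ to the $\iota k_{C_{\sigma,a}}$. For $E'=\rho_{\sigma'!}E$, the graded pieces of $E'\otimes\mathcal O_\sigma$ are the $\langle E,C_{\sigma,a}\rangle$. ∎

**Proposition 4.2.** *The counit $\Theta\Psi\to\mathrm{id}$ is an isomorphism.*

*Proof.* It suffices to show that $\rho_{\sigma'!}\rho_\sigma^*E\to j_{\sigma'}^*j_{\sigma*}E$ is an isomorphism for free $E$. By finite global dimension, we can check this on the underlying modules. So take a representable functor $k_{\ge a}$ on $\mathbb Z^\sigma$.

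At $b\in\mathbb Z^{\sigma'}$, the target is $k$ if $a_v\le b_v$ for all $v\in\sigma\cap\sigma'$, and is zero otherwise. The derived source is the homology of the nerve of the poset $O\cap J$, where
$$O=\{\theta:\langle v,\theta\rangle>a_v\ (v\in\sigma),\ \ \langle v,\theta\rangle<b_v+1\ (v\in\sigma')\}.$$
There is a linear form that vanishes on $\sigma\cap\sigma'$, is positive on the other generators of $\sigma$, and is negative on the other generators of $\sigma'$. Hence $O$ is nonempty exactly when the target is nonzero.

In that case cover $O$ by the nonempty convex open sets $O\cap(\theta+\mathbb R^n_{<0})$, for $\theta\in O\cap J$. The indices of the sets containing a given point form a nonempty poset closed under meets, so its nerve is contractible. By the nerve theorem [Lu, Theorem A.3.1], the nerve of $O\cap J$ has the homotopy type of $O$, which is convex. ∎

### Unit cubes

A *unit cube* is $Q=\prod_j(b_j-1,b_j)$ with $b\in J$. Write $D(Q)$ for the derived category of functors on $Q\cap J$.

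A functor $M$ on $J$ determines a sheaf $|M|$ on $\mathbb R^n$. This is the colimit-preserving construction that sends $k_{\ge\theta}$ to $k_{\theta+\mathbb R^n_{>0}}$. The stalk of $|M|$ at a point is the colimit of the $M(\theta)$ over $\theta$ strictly smaller in every coordinate, so the construction is exact.

**Lemma 4.3.** *The functor $\iota:D(Q)\to\mathcal B$ is an equivalence. If $C\subset Q$ is a difference of two open downward closed subsets of $\mathbb R^n$, then naturally*
$$\langle\iota M,C\rangle\simeq\Gamma_c(C,|M|)[n].\tag{4.1}$$

*Proof.* The representable functors on $Q\cap J$ are the boxes $k_{[\theta,b)}$. The object $\iota k_{[\theta,b)}$ is resolved by a tensor product of rank one factorizations, with exponents $b_j-\theta_j$ and $1-b_j+\theta_j$. In particular it is compact.

The generators of this resolution lie at the corners of the box and their integer translates. The object $\iota M$ vanishes at every corner except possibly $\theta$. Thus $\operatorname{Hom}(\iota k_{[\theta,b)},\iota M)=M(\theta)$, and $\iota$ is fully faithful. This is the calculation of [FU1].

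Every object of $\mathcal B$ is a sequential colimit of objects induced from the subposets $b+\frac1m\mathbb Z^n$. Apply the proof of Lemma 4.1 to the cone spanned by the $me_j$. It shows that $\mathcal B$ is generated by the half-open cubes of side $1/m$ in these grids.

In one variable, $\iota k_{[a,a+1)}=0$, since it is resolved by the factorization $(y,1)$. Hence
$$\iota k_{[a,c)}\simeq\iota k_{[c,a+1)}[1].\tag{4.2}$$
So these cubes all lie in the image of $D(Q)$, which proves essential surjectivity.

A projective resolution of $\iota M$ gives a natural map $\langle\iota M,C\rangle\to M\otimes^L_Qk_C$. It is an isomorphism on representables, because the only generator in $Q$ is the one at $\theta$. Hence it is always an isomorphism.

Let $D$ be open and downward closed. The open set $D\cap\prod(\theta_j,b_j)$ is contractible if $\theta\in D$, and empty otherwise. Therefore $M\otimes_Q^Lk_D\simeq\Gamma_c(D\cap Q,|M|)[n]$. Taking cones gives (4.1). ∎

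## 5. From factorizations to conic sheaves

First let $n=1$. For $\theta^0<\theta<\theta^0+1$, consider the ray $\mathbb R_{>0}e^{2\pi i\theta}$. Let $s$ be the value of $p/(2|q|)$ on it. Define $F_\theta\in\mathcal C$ as follows.

| Position of the ray | $F_\theta$ | $\Phi F_\theta$ |
|---|---|---|
| $q>0$ | $k_{\{q>0,\ t\ge-sq^2\}}[1]$ | $k_{(-\infty,s]}$ |
| $q=0$ | $k_{\{q=0,\ t\ge0\}}$ | $k_{\mathbb R}$ |
| $q<0$ | $k_{\{q\le0,\ t\ge sq^2\}}$ | $k_{(-\infty,s)}$ |

The last column follows because the Fourier–Sato transform takes a proper closed convex cone to the interior of its polar [KS, Lemma 3.7.10].

As $\theta$ increases, $s$ increases in the first row and decreases in the third. The last column shows that $\operatorname{Hom}(F_\theta,F_{\theta'})$ is $k$ for $\theta'\le\theta$, and zero otherwise. These are also the morphisms between representable functors.

The set $ss(F_\theta)$ consists of the rays of angles $\theta$ and $\theta^0$. The cone of $F_\theta\to F_{\theta'}$ is a shifted constant sheaf on a region bounded by the two corresponding half-parabolas, or by one of them and the positive $t$-axis. Its $ss$ consists of the rays of angles $\theta$ and $\theta'$. In particular, every unbounded interval corresponds under $\Phi$ to an object whose $ss$ contains a ray in $\{q=0\}$.

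For general $n$, apply Lemma 4.3 to $Q=\prod(\theta^0_j,\theta_j^0+1)$. Define a colimit-preserving functor
$$\kappa:\mathcal B\simeq D(Q)\to\mathcal C$$
by sending the representable at $\theta$ to $F_{\theta_1}\star\dots\star F_{\theta_n}$. It takes external products to $\star$-products. By the Künneth formula it is fully faithful on compact objects.

By (4.2) and periodicity, in one variable:
$$ss(\kappa\iota k_{[a,c)})\text{ consists of the rays of angles }a\text{ and }c\qquad(a<c<a+1\text{ in }J).\tag{5.1}$$

**Lemma 5.1.** *If $\kappa^R$ is the right adjoint of $\kappa$, then $\kappa\kappa^R\simeq\mathrm{id}$.*

*Proof.* For a basis of open boxes $U\subset\mathbb R^n$, we have $k_U=\Phi\kappa E_U$ with $E_U$ compact. The natural map
$$\varinjlim_{U\ni s}\operatorname{Hom}(E_U,E)\to(\Phi\kappa E)_s$$
is an isomorphism for compact $E$. Both sides preserve colimits, so it is always an isomorphism. Taking $E=\kappa^RF$ shows that the counit is an isomorphism on stalks. ∎

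For $E\in\mathcal B$, let $S(E)\subset\mathbb R^n\times\mathbb R^n_{>0}$ be the preimage of $ss(\kappa E)\cap(\mathbb C^*)^n$ under (1.1). For a sheaf $G$ on $\mathbb R^n$, put
$$SS^+(G)=\{(\theta,\xi):\xi\in\mathbb R^n_{>0},\ (\theta,-\xi)\in SS(G)\}.$$

**Proposition 5.2.** *If $M$ has bounded thin support, then $S(\iota M)\subset SS^+(|M|)+\mathbb Z^n$. If $M$ is supported in a unit cube $Q$, then $S(\iota M)=SS^+(|M|)$ over $Q$.*

*Proof.* We work over the interior of a box $B=\prod[a_j,c_j)$, with $a,c\in J$ and sides shorter than $\frac12$. For the second statement, take $\overline B\subset Q$.

The integer translates of the walls of $B$ cut $\mathbb R^n$ into half-open boxes. They give a finite filtration of $M$, whose quotients are its restrictions to these boxes. A complex supported in one box is built by colimits from indicators of sub-boxes. By (5.1), boxes that are not translates of $B$ contribute nothing to $S$ over the interior of $B$. So we may assume that $M$ is supported in $B$.

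Choose $g$ as in Lemma 3.2(2) for the sectors $[a_j,c_j]$. On $\{q>0\}$, the map in Lemma 3.2(1) is $(s;\zeta)=(p/2q;-q^2)$, and
$$-\zeta\,ds=\tfrac12(q\,dp-p\,dq)=\pi\xi\,d\theta.$$
This form is invariant under $SL_2(\mathbb R)$. So on these sectors, $\Phi g$ acts on microsupports by the cotangent lift of an increasing change of coordinates $s_j=s_j(\theta_j)$, applied to $(\theta,-\pi\xi)$. It therefore suffices to show that, up to a shift,
$$\Phi g\kappa\iota M\simeq s_*|M|.$$

Both sides preserve colimits and external products. So we need only compare the one-variable diagrams of representables $k_{[\theta,c)}$, for $a\le\theta<c$.

The sheaf $G_\theta=\Phi g\kappa\iota k_{[\theta,c)}$ has endomorphism algebra $k$. Its nonzero microsupport consists of the negative covectors at $s(\theta)$ and $s(c)$. By Gabriel's theorem it is a shifted constant sheaf on an interval. The interval is bounded, since the corresponding $ss$ has no ray in $\{q=0\}$. Hence $G_\theta$ is a shift of $k_{(s(\theta),s(c)]}=s_*|k_{[\theta,c)}|$.

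The maps $G_\theta\to G_a$ are nonzero of degree $0$, so all the shifts agree. Rescale the identifications so that these maps are the standard inclusions. Then the two diagrams agree. ∎

Let $\mathcal B_\Lambda=\kappa^{-1}(\mathcal C_\Lambda)$. By Lemma 3.2(3), it consists of the $E$ with $S(E)\subset\widetilde\Lambda$.

**Corollary 5.3.** $\Psi(\mathcal M)\subset\mathcal B_\Lambda$.

*Proof.* By Lemma 4.1, it suffices to treat $\iota k_C$ for a slab $C=C_{\sigma,a}$. The sheaf $|k_C|$ is the constant sheaf on $\{a_v<\langle v,\theta\rangle\le a_v+1\}$, so $SS^+(|k_C|)\subset\widetilde\Lambda$.

Fix $b\in J$. Then $k_C$ is the increasing union, over $N\in\mathbb N$, of its subfunctors supported on $C\cap\{\theta_j\ge b_j-N\text{ for all }j\}$. These sets are bounded because $\sigma$ is interior.

Proposition 5.2 gives the required inclusion for each subfunctor, away from the walls $\theta_j\in b_j+\mathbb Z$. The inclusion passes to the colimit, and $b$ is arbitrary. ∎

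## 6. Proof of Theorem 4

We now show that the fibres of $\Theta E$ along torus orbits detect the microsupport of $\kappa E$.

**Proposition 6.1.** *Let $E\in\mathcal B_\Lambda$ and let $\sigma$ be interior. Assume that no $(\theta,\xi)\in S(E)$ has $\xi$ in the relative interior of a cone properly containing $\sigma$. Let $\xi_0$ lie in the relative interior of $\sigma$, and let $\theta_*$ satisfy $\langle v,\theta_*\rangle=a_v\in\mathbb Z$ for all $v\in\sigma$. Then*
$$\langle E,C_{\sigma,a}\rangle=0\iff(\theta_*,\xi_0)\notin S(E).$$

*Proof. Step 1: a vanishing statement.* Let $\tau\subset\mathbb R^n_{\ge0}$ be a closed convex cone with nonempty interior. A *$\tau$-region* is a difference $D\setminus D'$, where $D$ and $D'$ are built by finite unions and intersections from half-spaces $\{\langle\zeta,\cdot\rangle<c\}$ with $\zeta\in\tau$.

Suppose $C$ is a bounded $\tau$-region and $G$ is a sheaf with no microsupport in $-\operatorname{int}\tau$ over a neighbourhood of $\overline C$. Then
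$$\Gamma_c(C,G)=0.\tag{6.1}$$
This is the propagation theorem [KS, Proposition 5.2.1], applied to the Verdier dual of $G$.

Take $\tau$ to be the sum of $\sigma$ and a narrow full-dimensional cone around $\xi_0$. For each $\sigma'\in\Sigma$ not containing $\sigma$, some linear form is nonnegative on $\sigma$, nonpositive on $\sigma'$, and positive at $\xi_0$. So we may assume that $\operatorname{int}\tau$ misses every such $\sigma'$. By hypothesis,
$$S(E)\cap(\mathbb R^n\times\operatorname{int}\tau)\subset\Pi_\sigma\times\sigma.\tag{6.2}$$

Put $\vartheta_v=\langle v,\theta\rangle-a_v$ and $\Pi=\{\vartheta=0\}$. We claim:

$(*)$ If $C$ is a thin $\tau$-region on which $\vartheta$ is bounded, and $\overline C\cap\Pi_\sigma=\emptyset$, then $\langle E,C\rangle=0$.

If $C$ is bounded, cut it by hyperplanes with normals in $\tau$ into pieces whose closures lie in unit cubes. This filters $k_C$. Each piece contributes zero by (4.1), Proposition 5.2, (6.1) and (6.2).

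For unbounded $C$, complete $\vartheta$ to affine coordinates $(\vartheta,r)$ with $r\in\mathbb R^d$. Put $\ell=\langle\xi_0,\theta-\theta_*\rangle$. For an open box $U=\prod(\alpha_i,\beta_i)\subset\mathbb R^d$, let
$$D_U=\{\alpha_i+K\ell<r_i<\beta_i-K\ell\text{ for all }i\}.$$
For large $K$, the normals of $D_U$ lie in any prescribed cone around $\xi_0$. The sets $C\cap D_U$ are bounded and exhaust $C$ as $U$ grows. Passing to the colimit proves $(*)$.

*Step 2: the local form along $\Pi$.* Let $\theta\in\Pi$. Write $E=\iota M$, with $M\in D(Q)$ for a unit cube $Q\ni\theta$. Near $(\theta,-\xi_0)$, the microsupport of $|M|$ lies in the conormal bundle of $\Pi$.

By [KS, Proposition 6.6.1], $|M|$ is microlocally isomorphic at this point to a constant sheaf on $\Pi$, with some fibre $V_\theta$. We have $V_\theta=0$ exactly when $(\theta,\xi_0)\notin S(E)$.

Apply (6.1) to the cones of the maps that represent this isomorphism. We obtain a neighbourhood of $\theta$ and a cone $\tau'\subset\tau$ around $\xi_0$ such that
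$$\langle E,C'\rangle\simeq V_\theta\otimes\Gamma_c(C'\cap\Pi,k)[n],\tag{6.3}$$
naturally for $\tau'$-regions $C'$ with closure in that neighbourhood.

Integer translations only shift $\langle E,\cdot\rangle$, and $\Pi$ is compact modulo such translations. So the size of the neighbourhood and the cone $\tau'$ can be chosen uniformly along $\Pi$. Choose $K$ so that the normals of the $D_U$ lie in $\tau'$.

*Step 3: replacing the slab by a tube.* For $0<\epsilon<1$, put
$$C^\epsilon=\{-\epsilon\le\vartheta_v<1-\epsilon\text{ for all }v\in\sigma\}.$$
For $\epsilon'<\epsilon$ there is a natural map $k_{C^\epsilon}\to k_{C^{\epsilon'}}$ of contravariant functors. Its kernel and cokernel are indicators of regions covered by $(*)$. The colimit as $\epsilon\to0$ is $k_{C_{\sigma,a}}$. Hence $\langle E,C_{\sigma,a}\rangle\simeq\langle E,C^{1/2}\rangle$.

Choose $\delta>0$ with $\xi_0+\delta v\in\tau'$ for all $v\in\sigma$. These vectors form a basis of the span of $\sigma$. For small $h>0$, the set
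$$T=\{-h\le\ell+\delta\vartheta_v<h\text{ for all }v\in\sigma\}$$
is a $\tau'$-region and a narrow tubular neighbourhood of $\Pi$ inside $C^{1/2}$.

Write $T=D\setminus D'$ with $D'\subset D$. The regions $C^{1/2}\cap D'$ and $C^{1/2}\setminus D$ are covered by $(*)$. Therefore
$$\langle E,C_{\sigma,a}\rangle\simeq\langle E,T\rangle.$$

*Step 4: gluing along $\Pi$.* Cover $\mathbb R^d$ by the cubes $U_m=\eta\big(m+(-\frac23,\frac23)^d\big)$, for $m\in\mathbb Z^d$ and small $\eta$. Then take $h$ so small that $T$ is narrower than the neighbourhoods of Step 2 and $K|\ell|<\eta/10$ on $T$.

The sets $T\cap D_{U_m}$ cover $T$ and have the same nerve as the $U_m$. This nerve is contractible. Their nonempty intersections have the form $T\cap D_U$, with $U$ a small open box.

The Čech resolution of $k_T$ expresses $\langle E,T\rangle$ as the homotopy colimit, over this nerve, of the complexes
$$\langle E,T\cap D_U\rangle\simeq V_\theta\otimes\Gamma_c(U,k)[n].$$
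By (6.3), all transition maps are isomorphisms. Hence $\langle E,T\rangle\simeq V_{\theta_*}[n-d]$, which proves the proposition. ∎

**Proof of Theorem 4.** We first show that for $E\in\mathcal B_\Lambda$,
$$\kappa E=0\iff\Theta E=0.$$

If $\kappa E=0$, then $S(E)$ is empty. Proposition 6.1 applies to every interior cone, and Lemma 4.1 gives $\Theta E=0$.

If $\kappa E\ne0$, then $S(E)\ne\emptyset$ by Lemma 3.2(3). Choose $\sigma$ maximal among the cones whose relative interior contains some $\xi$ with $(\theta,\xi)\in S(E)$. Proposition 6.1 gives a nonzero $\langle E,C_{\sigma,a}\rangle$, so $\Theta E\ne0$.

By Lemma 5.1, the functor $\kappa:\mathcal B_\Lambda\to\mathcal C_\Lambda$ has a fully faithful right adjoint. By Proposition 4.2 and Corollary 5.3, so does $\Theta:\mathcal B_\Lambda\to\mathcal M$. Each is therefore the quotient by its kernel. The kernels agree, so
$$\kappa\Psi:\mathcal M\xrightarrow{\ \sim\ }\mathcal C_\Lambda.$$
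Pass to compact objects and apply Lemma 3.1. ∎

Theorem 1 follows from Theorem 4 and Proposition 2.5.

## 7. Proofs of the corollaries

Suppose the exponent vectors of a polynomial are linearly independent. Then $Df=\sum c_vx^vv$ satisfies (2.1), so the polynomial is globally nondegenerate. We can take $A$ to be the set of exponents and $\Sigma$ to consist of all subsets of $A$. Then $U_\Sigma=\mathbb A^A$.

If there are $n$ exponents, the degrees of the units $u_j$ are linearly independent. We may then set $u_j=1$ and divide the grading group by these degrees, without changing the category.

**Proof of Corollary 2.** The exponents are the rows of $(a_{ij})$. After setting $u_j=1$, the function $w$ becomes $f^T$. The grading group becomes
$$\Big(\bigoplus_i\mathbb Z\vec z_i\oplus\mathbb Z\vec c\Big)\Big/\Big\langle\sum_ia_{ij}\vec z_i-\vec c\ :\ 1\le j\le n\Big\rangle,$$
which is the maximal grading group of $f^T$. Apply Theorem 1. ∎

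When $f$ is weighted homogeneous with positive weights and an isolated critical point, the global category is that of the Milnor open book at the origin. Indeed, Euler's identity gives $\lambda/f>0$ at every tangency, so every ball is admissible with small $r$. A weighted dilation carries these triples to those of the global definition.

**Proof of Corollary 3.** The exponents of $\sum\zeta_if_i$ lie in an affine hyperplane not through the origin. So $\Gamma$ is their convex hull, the Cayley polytope, and Theorem 1 applies.

Let $v_i$ be the rows of $(a_{ij})$. The exponents of $x_0(f-1)$ are $e_0$ and the $e_0+v_i$. They are linearly independent, and the transposed polynomial is $f^T+z_0z_1\cdots z_n$.

The exponents of $x_0f$ are the $e_0+v_i$. Setting $u_1=\dots=u_n=1$ gives $w=f^T+u_0z_1\cdots z_n$, with $u_0$ invertible. Rename $u_0$ as $z_0$. ∎

As a check, take $f=x_1\cdots x_n$. The mirror function is $z(u_1+\dots+u_n)$. By algebraic Knörrer periodicity, $\mathrm{MF}(\Sigma)$ is the derived category of the pair of pants $\{\sum u_j=0\}\subset\mathbb G_m^n/\mathbb G_m$. This recovers Nadler's theorem [N].
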